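\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cC{\mathcal{C}}
\def\cX{\mathcal{X}}
\def\Br{\mathrm{Br}}

\title{How many quartic double solids are birational to a given one?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irrational nodal quartic double solid with at least seven nodes
is birational to at most countably many nodal quartic double solids.
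It has a birational model over $\overline{\Q}$ only if it is itself defined over $\overline{\Q}$.
The same holds for all standard conic bundles over rational surfaces
with $\Delta\sim-2K_S$ and $K_S^2\leqslant 3$.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

A \emph{nodal quartic double solid} is a double cover of $\P^3$
whose branch divisor is a quartic surface with at worst ordinary double points.
Cheltsov, Przyjalkowski and Shramov \cite{CPS} reduced the rationality problem for these threefolds
to a conjecture of Shokurov on conic bundles.
That conjecture was recently proved by Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ}.
The outcome is as follows.

\begin{theorem}[{\cite{CPS}, \cite{CKPZ}}]
\label{theorem:known}
A nodal quartic double solid is irrational if and only if either it is $\Q$-factorial,
or it has exactly six nodes and is birational to a smooth cubic threefold.
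\end{theorem}

The next problem is to tell the irrational ones apart.
Smooth quartic double solids are distinguished by their intermediate Jacobians,
by \cite{CG} and the Torelli theorem \cite{Debarre}.
For a stable version concerning very general smooth double solids, see \cite{Voisin}.
This method gives nothing when there are at least seven nodes.
Indeed, a $\Q$-factorial double solid with $n$ nodes has an intermediate Jacobian of dimension $10-n$,
and for $n\geqslant 7$ it is a product of Jacobians of curves.
The numerical invariant used in \cite{CKPZ} sees only the number $n$.
Sarkisov's rigidity theorem \cite{Sarkisov} does not apply either,
since these Fano threefolds are birational to conic bundles.
Its recent extensions in \cite{PS} leave aside a birationally bounded class of conic bundles.

We show that in this range birational equivalence does not collapse any moduli.
No generality assumption is needed.

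\begin{theorem}
\label{theorem:countable}
Let $X$ be an irrational nodal quartic double solid with at least seven nodes.
Then, up to isomorphism, at most countably many nodal quartic double solids are birational to $X$.
\end{theorem}

We derive this from a statement about fields of definition.

\begin{theorem}
\label{theorem:field}
Let $X$ be as in Theorem~\ref{theorem:countable}, and let $\Bbbk\subset\C$ be an algebraically closed subfield.
If some threefold birational to $X$ is defined over $\Bbbk$,
then the branch quartic of $X$ is defined over $\Bbbk$ in suitable coordinates.
\end{theorem}

One cannot replace seven by six in these theorems.

\begin{example}[{see \cite[Example~1.4]{CPS}}]
\label{example:cubic}
Let $V$ be a smooth cubic threefold.
The projection from a general point $P\in V$ makes $V$ birational to a quartic double solid $X_P$ with six nodes,
and the blow up of $P$ is a small resolution of $X_P$.
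Since $X_P$ has finitely many small resolutions and $\mathrm{Aut}(V)$ is finite,
we get three moduli of irrational double solids in one birational class.
\end{example}

The distinction made by Theorem~\ref{theorem:countable} is invisible
both to Hodge theory and to deformation invariants.

\begin{corollary}
\label{corollary:Hodge}
For each $n=7,8,9,10$, there is a connected family of $\Q$-factorial quartic double solids with $n$ nodes
that has constant intermediate Jacobian and contains uncountably many birational classes.
\end{corollary}

The natural setting for the proof is the following.
Let $X\to S$ be a standard conic bundle over a rational surface, with discriminant curve $\Delta$.
We say that it is \emph{of Calabi--Yau type} if $\Delta\sim-2K_S$,
and we then call $d=K_S^2$ its \emph{degree}.
The double cover of $S$ branched over $\Delta$ is a nodal K3 surface.
We write $B(X)$ for its minimal resolution.

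\begin{theorem}
\label{theorem:main}
Let $X\to S$ be a conic bundle of Calabi--Yau type of degree $d\leqslant 3$.
Suppose that $X$ is birational to a threefold defined over an algebraically closed subfield $\Bbbk\subset\C$.
Then $B(X)$, the pair $(S,\Delta)$ and the discriminant double cover of $\Delta$ are defined over $\Bbbk$.
In particular, a birational class of threefolds contains at most countably many such conic bundles,
up to fiberwise birational equivalence.
\end{theorem}

The proof has two steps.
First, a birationally constant family of such conic bundles over a curve cannot degenerate.
Here we adapt the principle of Matsusaka and Mumford \cite{MM} that a non-ruled fiber cannot be contracted,
and we use the minimal model theory of Brauer classes on surfaces (cf.~\cite{CI}).
The remaining mild degenerations are excluded by the quantum computation of \cite{CKPZ}.

Second, a complete family without degenerations is isotrivial.
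Results of this kind for Enriques and K3 surfaces are known from automorphic forms,
see \cite{Borcherds}, \cite{BKPS} and especially \cite{Yoshikawa}.
In our families the curve $\Delta$ may acquire nodes.
We deal with them by passing to Prym varieties, and obtain the identity
\[
4\lambda_{\mathrm{Prym}}=(d-4)\lambda_{\mathrm{K3}}
\]
between the degrees of the two Hodge bundles.

These results fall short of a birational classification.
We do not prove that the countable sets above are finite.
We also say nothing about $\Q$-factorial double solids with six nodes, for which $d=4$.

\begin{question}
Let $X$ be a conic bundle of Calabi--Yau type.
Does the birational class of $X$ determine the rational transcendental Hodge structure of $B(X)$?
\end{question}

\medskip

Here is the plan.
Section~\ref{section:conic} collects the results on conic bundles that we need.
The two steps above are carried out in Sections~\ref{section:reduction} and~\ref{section:complete}.
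Section~\ref{section:solids} contains the proofs of the results stated in this introduction.

\medskip
{\bf Notation and conventions.}
The ground field is $\C$ unless another one is specified.
We write $\sim$, $\sim_\Q$ and $\equiv$ for linear, $\Q$-linear and numerical equivalence.
A variety is \emph{ruled} if it is birational to $Y\times\P^1$ for some $Y$.
A nodal curve is reduced, but it may be smooth or disconnected.
The intermediate Jacobian of a threefold $X$ is denoted by $\mathrm{J}(X)$.

\section{Conic bundles of Calabi--Yau type}
\label{section:conic}

Let $S$ be a smooth projective rational surface, and let $\alpha\in\Br(\C(S))$ be the class of a conic.
Denote by $\Delta$ the ramification curve of $\alpha$.
The residues of $\alpha$ define a double cover of the normalization of $\Delta$,
which is non-trivial over every component.
We call the pair $(S,\alpha)$ \emph{admissible} if $\Delta$ is nodal
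and this cover is branched exactly at the preimages of the nodes.

The following facts are classical, see \cite{AM}, \cite{Beauville}, \cite{Sarkisov} and the survey \cite{Prokhorov}.

\begin{theorem}
\label{theorem:standard}
In the above notation, the following assertions hold.
\begin{itemize}
\item[(i)] The class $\alpha$ is determined by its residues.
\item[(ii)] There is a birational morphism $S'\to S$ such that $(S',\alpha)$ is admissible.
\item[(iii)] The pair $(S,\alpha)$ is admissible if and only if $\alpha$ is the class
of the generic fiber of a standard conic bundle $X\to S$.
In this case $\Delta$ is the discriminant curve,
and $\dim\mathrm{J}(X)=\frac12\Delta\cdot(K_S+\Delta)$.
\end{itemize}
\end{theorem}

In particular, $\dim\mathrm{J}(X)=d$ for a conic bundle of Calabi--Yau type of degree $d$.

For a smooth projective variety $X$, consider quantum multiplication by the Euler vector field
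on the even big quantum cohomology of $X$,
over an algebraic closure of the fraction field of the coefficient ring (see \cite[\S2]{CKPZ}).
Let $m(X)$ be the largest algebraic multiplicity of an eigenvalue of this operator.
Thus $m(X)\leqslant\dim H^{\mathrm{even}}(X,\Q)$.
We use quantum cohomology only through the next two theorems.

\begin{theorem}[{\cite{Iritani}, \cite[\S5]{KKPY}, cf.~\cite[Theorem~5.6]{Cai}}]
\label{theorem:m}
The number $\max\{m(X),2\}$ is a birational invariant of smooth projective rationally connected threefolds.
\end{theorem}

Indeed, by Iritani's decomposition theorem, blowing up a smooth center $Z$ of codimension $r$
adds $r-1$ copies of the list of multiplicities of $Z$ to that of $X$.
For points and curves these multiplicities are at most $2$, and weak factorization does the rest.

\begin{theorem}[{\cite{CKPZ}}]
\label{theorem:CKPZ}
Let $X\to S$ be a standard conic bundle over a rational surface, with discriminant curve $\Delta$.
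\begin{itemize}
\item[(i)] The threefold $X$ is rational if and only if $|2K_S+\Delta|=\varnothing$
and $\mathrm{J}(X)$, with its principal polarization, is a product of Jacobians of curves.
\item[(ii)] If $2K_S+\Delta$ is nef, then multiplication by the Euler vector field
has an eigenvalue of multiplicity exactly $\rho(S)+2$.
\end{itemize}
\end{theorem}

The even cohomology of $X$ has dimension $2\rho(S)+4$, and $\rho(S)=10-K_S^2$.
So for a conic bundle of Calabi--Yau type of degree $d$ we get
\begin{equation}
\label{eq:m}
m(X)=12-d\geqslant 3.
\end{equation}

\begin{corollary}
\label{corollary:invariance}
Let $V$ be a threefold birational to a conic bundle of Calabi--Yau type of degree $d\leqslant 3$.
Then $V$ is not ruled.
If $X'\to S'$ is a standard conic bundle birational to $V$, with discriminant curve $\Delta'$,
then $|2K_{S'}+\Delta'|\neq\varnothing$.
If $X'$ is of Calabi--Yau type, then its degree is $d$.
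\end{corollary}

\begin{proof}
The threefold $V$ is rationally connected, and it is irrational by Theorem~\ref{theorem:CKPZ}(i).
Since rationally connected surfaces are rational, $V$ is not ruled and $S'$ is rational.
A principally polarized abelian variety of dimension at most $3$ is a product of Jacobians.
By \cite{CG}, this property of the intermediate Jacobian is birationally invariant,
so $\mathrm{J}(X')$ has it.
Hence $|2K_{S'}+\Delta'|\neq\varnothing$ by Theorem~\ref{theorem:CKPZ}(i).
The last assertion follows from \eqref{eq:m} and Theorem~\ref{theorem:m}.
\end{proof}

We need a version of this for singular surfaces.

\begin{lemma}
\label{lemma:surface}
Let $V$ and $d$ be as in Corollary~\ref{corollary:invariance}.
Let $P$ be a normal projective surface,
and let $\alpha\in\Br(\C(P))$ be the class of a conic whose function field is $\C(V)$.
Denote by $\Delta_P$ the sum of all curves on $P$ along which $\alpha$ is ramified.
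\begin{itemize}
\item[(i)] One has $|2K_P+\Delta_P|\neq\varnothing$.
\item[(ii)] Suppose that $2K_P+\Delta_P\sim 0$, that $K_P$ is $\Q$-Cartier, and that $K_P^2=d$.
Then $P$ has Du Val singularities.
If $\nu\colon\widetilde P\to P$ is the minimal resolution,
then $(\widetilde P,\alpha)$ is admissible with ramification curve $\nu^*\Delta_P$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a resolution $\nu\colon S\to P$ such that $(S,\alpha)$ is admissible,
and let $\Delta$ be the ramification curve on $S$.
By Corollary~\ref{corollary:invariance}, there is a divisor $G\in|2K_S+\Delta|$.
Then $\nu_*G\in|2K_P+\Delta_P|$, which proves (i).

Under the assumptions of (ii) we have $\nu_*G=0$.
Suppose that $G\neq 0$. Then $G^2<0$, so there is a $\nu$-exceptional curve $E$ with $(2K_S+\Delta)\cdot E<0$.
If $E\not\subset\Delta$, then $E$ is a $(-1)$-curve and $\Delta\cdot E\leqslant 1$.
If $E\subset\Delta$, then
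\[
0>(2K_S+\Delta)\cdot E=4p_a(E)-4-E^2+(\Delta-E)\cdot E.
\]
Thus $E\cong\P^1$. A non-trivial double cover of $\P^1$ has at least two branch points,
so $(\Delta-E)\cdot E\geqslant 2$.
It follows that $E^2=-1$ and $(\Delta-E)\cdot E=2$.

In both cases, contracting $E$ gives an admissible pair again.
In the first case no node is created.
In the second case two nodes are replaced by one, and the cover stays branched on both of its branches.
Repeating this, we may assume that $G=0$.

Now $S$ is the base of a conic bundle of Calabi--Yau type that is birational to $V$.
Hence $K_S^2=d$ by Corollary~\ref{corollary:invariance}.
Write $K_S=\nu^*K_P+A$, where $A$ is $\nu$-exceptional.
Then $A^2=K_S^2-K_P^2=0$, so $A=0$.
Therefore $P$ has Du Val singularities and $\nu$ is the minimal resolution.
Finally, $\Delta-\nu^*\Delta_P$ is exceptional and numerically trivial, so it is zero.
\end{proof}

\section{From birationally constant families to complete ones}
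\label{section:reduction}

Let $\Gamma$ be a smooth irreducible projective curve, let $\Gamma^\circ\subset\Gamma$ be a dense open subset, and let
\[
\cX^\circ\longrightarrow\cS^\circ\longrightarrow\Gamma^\circ
\]
be a smooth projective family of conic bundles $X_t\to S^\circ_t$ of Calabi--Yau type of degree $d\leqslant 3$.
In this section and the next one, we assume that \emph{$\cX^\circ$ is birational over $\Gamma$ to a product $V\times\Gamma$}.
Then a general $X_t$ is birational to $V$, so Corollary~\ref{corollary:invariance} applies to $V$.

Put $L=\C(\cS^\circ)$, and let $\alpha\in\Br(L)$ be the class of the generic conic.
Denote by $S_\eta$ the generic fiber of $\cS^\circ\to\Gamma^\circ$,
and by $\Delta_\eta\sim-2K_{S_\eta}$ the discriminant curve on it.
Our aim is to fill in the missing fibers.

\begin{proposition}
\label{proposition:reduction}
There is a normal projective threefold with a morphism $f\colon\cS\to\Gamma$ whose generic fiber is $S_\eta$,
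such that the following holds for the closure $\cD\subset\cS$ of $\Delta_\eta$ and for every $t\in\Gamma$.
\begin{itemize}
\item[(i)] The fiber $S_t$ is an integral rational surface with Du Val singularities.
\item[(ii)] One has $2K_{\cS/\Gamma}+\cD\sim f^*M$ for a divisor $M$ on $\Gamma$. In particular, $\cD$ is Cartier.
\item[(iii)] The class $\alpha$ is unramified along $S_t$.
Its specialization $\alpha_t$ forms an admissible pair with the minimal resolution of $S_t$,
and the ramification curve of this pair is the pull-back of $\cD$.
\end{itemize}
\end{proposition}

For $t\in\Gamma$, let $\varpi$ be a local parameter at $t$.
The divisor $V\times\{t\}$ defines a valuation $w_t$ of $\C(\cX^\circ)$
with residue field $\C(V)$ and with $w_t(\varpi)=1$.
Let $v_t$ be its restriction to $L$.

\begin{lemma}
\label{lemma:valuation}
The valuation $v_t$ is divisorial, and $\alpha$ is unramified at $v_t$.
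The specialization $\alpha_t$ is the class of a conic whose function field is $\C(V)$.
\end{lemma}

\begin{proof}
Let $L_t$ be the residue field of $v_t$.
Since $\C(\cX^\circ)$ has transcendence degree $1$ over $L$,
the field $\C(V)$ has transcendence degree at most $1$ over $L_t$.
So $L_t$ has transcendence degree $2$ over $\C$, which means that $v_t$ is divisorial.

We can write the generic conic as $z^2=ax^2+by^2$ with $v_t(a)=0$ and $v_t(b)\in\{0,1\}$.
This equation defines a regular two-dimensional scheme, proper over the valuation ring of $v_t$.
If the center of $w_t$ on it were a closed point, then $V$ would be ruled by \cite{Abhyankar}.
This contradicts Corollary~\ref{corollary:invariance}.
Hence the center is a component of the special fiber.
If $v_t(b)=1$, such a component has function field $L_t(\sqrt{a})(y)$, and $V$ is again ruled.
Thus $v_t(b)=0$, and the special fiber is a smooth conic with function field $\C(V)$.
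\end{proof}

Blow up the nodes of $\Delta_\eta$, and denote by $E_\eta$ the exceptional divisor.
Extend the resulting surface to a smooth projective threefold $Y\to\Gamma$.
Let $R\subset Y$ be the closure of the reduced preimage of $\Delta_\eta$.
For all but finitely many $t$, the valuation $v_t$ is given by the fiber $Y_t$.
So, after blowing up inside finitely many fibers, we may assume that for \emph{every} $t$
the valuation $v_t$ is given by a component of $Y_t$,
and $R+(Y_t)_{\mathrm{red}}$ has simple normal crossings.

Let $T\subset\Gamma$ be a finite set containing all critical values of $Y\to\Gamma$, and put
\[
\Lambda=\frac12R+\sum_{t\in T}(Y_t)_{\mathrm{red}}.
\]
Run the $(K_Y+\Lambda)$-minimal model program over $\Gamma$ (see \cite{FA}).
On the generic fiber we have $K_Y+\Lambda\sim_\Q\frac12E_\eta$.
So the program ends with a $\Q$-factorial dlt minimal model $(\cS,\Lambda_\cS)$ whose generic fiber is $S_\eta$.
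Enlarging $T$ changes $\Lambda$ by a pull-back from $\Gamma$ and does not affect the steps of the program.
Therefore, when we study the fiber over a given point $t$, we may assume that $t\in T$.

\begin{lemma}
\label{lemma:different}
Let $(Z,\Lambda_Z)$ be one of the pairs occurring in this program,
and suppose that $v_t$ is given by a divisor $P\subset Z$.
Define the different $\Theta$ by $(K_Z+\Lambda_Z)|_P=K_P+\Theta$.
Then $\Theta\geqslant\frac12\Delta_P$, where $\Delta_P$ is the ramification divisor of $\alpha_t$ on $P$.
\end{lemma}

\begin{proof}
The surface $P$ is normal, because the pair is dlt.
Let $C\subset P$ be a curve whose coefficient in $\Theta$ is less than $\frac12$.
All coefficients of $\Lambda_Z$ are at least $\frac12$.
So the formula for the different \cite[Chapter~16]{FA} shows that $Z$ is smooth at the generic point of $C$,
and that $P$ is the only component of $\Lambda_Z$ containing $C$.

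Near the fiber over $t$, the ramification divisor of $\alpha$ is contained in the support of $\Lambda_Z$.
It does not contain $P$ by Lemma~\ref{lemma:valuation}.
By purity, $\alpha$ comes from $\Br(\O_{Z,C})$.
Hence $\alpha_t$ comes from $\Br(\O_{P,C})$, so that $C\not\subset\Delta_P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:reduction}]
In the situation of Lemma~\ref{lemma:different},
Lemmas~\ref{lemma:valuation} and~\ref{lemma:surface}(i) provide a divisor $G\in|2K_P+\Delta_P|$. Then
\begin{equation}
\label{eq:effective}
(K_Z+\Lambda_Z)|_P\sim_\Q\frac12G+\Big(\Theta-\frac12\Delta_P\Big),
\end{equation}
and both summands are effective.
So $P$ is not covered by curves that are negative with respect to $K_Z+\Lambda_Z$.
Hence the program never contracts $P$, and we may take $Z=\cS$.

The divisor $K_\cS+\Lambda_\cS$ is nef over $\Gamma$ and is $\Q$-linearly equivalent to a vertical divisor.
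By Zariski's lemma, it is numerically trivial on all fibers.
Now \eqref{eq:effective} gives
\[
2K_P+\Delta_P\sim 0,\qquad \Theta=\frac12\Delta_P.
\]
Another component of $S_t$ meeting $P$ would meet it along a curve with coefficient $1$ in $\Theta$.
Since $S_t$ is connected, there are no other components.
Since $v_t(\varpi)=1$, we get $S_t=P$.
As $P$ is normal and Cartier, $\cS$ is smooth at the generic point of each curve on $P$.
Therefore $\Theta=\frac12\cD|_P$, that is, $\cD|_P=\Delta_P$.

The divisor $K_P=K_\cS|_P$ is $\Q$-Cartier, and $K_P^2=K_\cS^2\cdot S_t=d$.
Thus Lemma~\ref{lemma:surface}(ii) gives (i) and (iii).
By (i), the threefold $\cS$ is Gorenstein.
Finally, $2K_{\cS/\Gamma}+\cD$ is linearly trivial on the generic fiber, and all fibers are integral.
This gives (ii).
\end{proof}

\section{Complete families}
\label{section:complete}

We keep the notation and assumptions of Section~\ref{section:reduction}, and prove the following.

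\begin{theorem}
\label{theorem:isotrivial}
The K3 surfaces $B(X_t)$ for $t\in\Gamma^\circ$ are all isomorphic.
\end{theorem}

The conclusions of Proposition~\ref{proposition:reduction} survive a finite base change,
and we make such base changes freely.
By \cite{Artin}, we may assume that $\cS\to\Gamma$ has a simultaneous minimal resolution
$g\colon\widetilde\cS\to\Gamma$, where $\widetilde\cS$ is a smooth proper algebraic space.
Let $D$ be the pull-back of $\cD$ to $\widetilde\cS$, let $F$ be a fiber of $g$, and put
\[
K=K_{\widetilde\cS/\Gamma},\qquad \lambda=\frac12\deg M.
\]
Then $D\to\Gamma$ is a family of nodal curves, and
\[
D\equiv-2K+2\lambda F,\qquad K^2\cdot F=d.
\]
We compare the two numbers
\[
\kappa=(K+D)^2\cdot D,\qquad \chi=\deg Rg_*\O_D
\]
in two ways. The first one uses only the ambient surfaces.

\begin{lemma}
\label{lemma:GRR}
One has $\kappa-4\chi=2(d-4)\lambda$.
\end{lemma}

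\begin{proof}
Expanding the product, we find
\[
\kappa=(-K+2\lambda F)^2\cdot(-2K+2\lambda F)=-2K^3+10d\lambda.
\]
Let $c_2$ be the second Chern class of the relative tangent bundle of $g$.
The fibers are rational, so $Rg_*\O=\O_\Gamma$.
The Grothendieck--Riemann--Roch formula then gives $K\cdot c_2=0$ and $(K^2+c_2)\cdot F=12$.
Applying it to $\O(-D)$, we obtain
\begin{align*}
\chi&=\frac{D^3}{6}+\frac{K\cdot D^2}{4}+\frac{(K^2+c_2)\cdot D}{12}\\
&=\frac{-8K^3+24d\lambda}{6}+\frac{4K^3-8d\lambda}{4}+\frac{-2K^3+24\lambda}{12}
=-\frac{K^3}{2}+2d\lambda+2\lambda.
\end{align*}
The terms with $K^3$ cancel in $\kappa-4\chi$, and the assertion follows.
\end{proof}

The second one uses the discriminant double covers.
It is a form of the known expression for the Hodge class of a family of Prym varieties (cf.~\cite{FL}).
We give a proof, because our curves need not be stable or generically smooth.

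\begin{lemma}
\label{lemma:Prym}
One has $\kappa-4\chi\geqslant 0$.
\end{lemma}

\begin{proof}
Near a node of a fiber, $D$ is given analytically either by $xy=\varpi^e$ with $e\geqslant 1$, or by $xy=0$.
Call nodes of the first kind \emph{isolated}, and let $N$ be the sum of their exponents $e$.
Let $\cC$ be the normalization of $D$.
After a base change, the preimage in $\cC$ of the non-isolated nodes is a disjoint union $\Sigma$ of sections
lying in the smooth locus of $\cC\to\Gamma$.
Put $\omega=K_{\cC/\Gamma}$. Then $\omega\cdot\Sigma=-\Sigma^2$, so that
\begin{equation}
\label{eq:kappa}
\kappa=(\omega+\Sigma)^2=\omega^2-\Sigma^2.
\end{equation}
The quotient $\O_\cC/\O_D$ is a sum of structure sheaves of sections.
Hence $\chi$ is the degree of the Hodge bundle of $\cC\to\Gamma$, and Noether's formula reads
\begin{equation}
\label{eq:Noether}
12\chi=\omega^2+N.
\end{equation}

By Proposition~\ref{proposition:reduction}(iii) and purity, $\alpha$ is unramified on $\widetilde\cS\setminus D$.
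Its residue is an \'etale double cover of the smooth locus of $D\to\Gamma$.
On each fiber, this cover restricts to the residue of $\alpha_t$.
Extend it to a finite double cover $\cC'\to\cC$ with $\cC'$ normal.
By admissibility, the cover has non-trivial monodromy around each branch of each node of each fiber.
Thus it is branched along $\Sigma$.

At an isolated node, the local fundamental group of $\cC$ is $\Z/e\Z$.
It is generated by a loop in a branch of the fiber.
So $e$ is even, and the cover is locally given by
\[
\xi\zeta=\varpi^{e/2},\qquad x=\xi^2,\quad y=\zeta^2.
\]
Therefore $\cC'\to\Gamma$ is a family of nodal curves with smooth general fiber,
and the sum of the exponents of its nodes is $N/2$.
Its relative canonical class is the pull-back of $\omega+\frac12\Sigma$.
If $\chi'$ is the degree of its Hodge bundle, then
\[
12\chi'=2\Big(\omega+\frac12\Sigma\Big)^2+\frac N2=2\omega^2-\frac32\Sigma^2+\frac N2.
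\]
Together with \eqref{eq:kappa} and \eqref{eq:Noether}, this gives
\begin{equation}
\label{eq:Prym}
\chi'-\chi=\frac{\kappa-4\chi}{8}.
\end{equation}
The left hand side is the degree of the anti-invariant summand of the Hodge bundle of $\cC'\to\Gamma$.
It is non-negative by Fujita's semipositivity theorem \cite{Fujita}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:isotrivial}]
Since $d\leqslant 3$, Lemmas~\ref{lemma:GRR} and~\ref{lemma:Prym} give $\lambda\leqslant 0$.
After a base change, we have $M\sim 2H$ for a divisor $H$ on $\Gamma$.
The relation $\cD\sim 2(f^*H-K_{\cS/\Gamma})$ defines a double cover $\mathcal{B}\to\cS$.
It is a projective family of K3 surfaces with Du Val singularities,
and $K_{\mathcal{B}/\Gamma}$ is the pull-back of $H$.

After another base change, take a simultaneous resolution of $\mathcal{B}\to\Gamma$.
The orthogonal complement of the pull-back of an ample class gives a polarized variation of Hodge structure on all of $\Gamma$.
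Its bundle of $(2,0)$-classes is $\O_\Gamma(H)$, which has degree $\lambda\leqslant 0$.
The curvature of the Hodge metric on this bundle is non-negative,
and it is positive wherever the differential of the period map is non-zero.
Hence the period map is constant.

The family $\mathcal{B}$ agrees with the original family of double covers over a dense open subset of $\Gamma^\circ$.
So the period map of a simultaneous resolution of the original family is constant as well.
By the local Torelli theorem, all its fibers are isomorphic.
\end{proof}

\begin{remark}
Lemma~\ref{lemma:GRR} and \eqref{eq:Prym} combine to $4(\chi'-\chi)=(d-4)\lambda$.
This is the identity mentioned in Section~\ref{section:intro}.
For $d=4$ it imposes no condition on $\lambda$, which is why the argument stops there.
\end{remark}

\section{Birational quartic double solids}
\label{section:solids}

We start with arbitrary conic bundles of Calabi--Yau type.

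\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $V$ be a threefold over $\Bbbk$ such that $X$ is birational to $V_\C$.
The conic bundle $X\to S$ and the birational map are defined over a finitely generated extension of $\Bbbk$ inside $\C$.
Spread them out over an irreducible affine $\Bbbk$-variety $U$, so that $X=X_u$ for a point $u\in U(\C)$
lying over the generic point of $U$.
Shrinking $U$, we may assume that all fibers are conic bundles of Calabi--Yau type of degree $d$,
and that the birational map restricts to a birational map on each fiber.

Choose a point $u'\in U(\Bbbk)$, and join $u$ and $u'$ by an irreducible curve in $U_\C$.
Theorem~\ref{theorem:isotrivial} applies to the family over the normalization of this curve.
Thus $B(X)\cong B(X_{u'})$, so $B(X)$ is defined over $\Bbbk$.

A K3 surface has no non-zero vector fields.
Hence the covering involution $\iota$ of $B(X)$ is defined over $\Bbbk$ too.
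The quotient $B(X)/\iota$ is the blow up of $S$ at the nodes of $\Delta$.
The exceptional curves of this blow up are rigid, so they are defined over $\Bbbk$.
It follows that $S$ is defined over $\Bbbk$, and so is $\Delta$, which is the image of the fixed locus of $\iota$.
The normalization of $\Delta$ has finitely many double covers branched exactly over the nodes,
and all of them are defined over $\Bbbk$.
This proves the first assertion.

Every threefold is defined over a countable algebraically closed field.
Over such a field there are only countably many pairs $(S,\Delta)$ with a double cover of $\Delta$.
So the second assertion follows from Theorem~\ref{theorem:standard}(i).
\end{proof}

Now let $X$ be a $\Q$-factorial quartic double solid with $n\geqslant 1$ nodes, and let $Q$ be its branch quartic.
The projection from a node makes $Q$ birational to a double plane branched over a sextic curve.
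By \cite[Theorem~4.2]{CPS}, the threefold $X$ is birational to a standard conic bundle $W\to S$
such that $S$ is obtained from this plane by $n-1$ blow ups,
the discriminant curve $\Delta$ is the proper transform of the sextic, and $\Delta\sim-2K_S$.
In other words, $W$ is of Calabi--Yau type of degree $10-n$, and $B(W)$ is the minimal resolution of $Q$.

\begin{proof}[Proof of Theorem~\ref{theorem:field}]
By Theorem~\ref{theorem:known}, the threefold $X$ is $\Q$-factorial.
Since $n\geqslant 7$, Theorem~\ref{theorem:main} shows that the minimal resolution of $Q$ is defined over $\Bbbk$.
Line bundles on a K3 surface are rigid, so the pull-back of $\O_Q(1)$ is defined over $\Bbbk$.
The quartic $Q$ is the image of the morphism given by its complete linear system.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:countable}]
Let $X'$ be a nodal quartic double solid birational to $X$.
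By \eqref{eq:m}, we have $m(W)=n+2\geqslant 9$.
A smooth cubic threefold and a smooth quartic double solid have $m\leqslant 4$.
So Theorems~\ref{theorem:m} and~\ref{theorem:known} show that $X'$ is singular and $\Q$-factorial.
By Corollary~\ref{corollary:invariance}, it has exactly $n$ nodes.

Let $\Bbbk$ be a countable algebraically closed field of definition of $X$.
By Theorem~\ref{theorem:field}, the branch quartic of $X'$ is projectively equivalent to a quartic over $\Bbbk$.
There are only countably many of those.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:Hodge}]
The double solid of Artin and Mumford \cite{AM} is irrational and has ten nodes,
so it is $\Q$-factorial by Theorem~\ref{theorem:known}.
By \cite[\S3]{Clemens}, this means that its nodes impose independent conditions on quadrics.
They then impose independent conditions on quartics, so they can be smoothed independently.
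Keeping $n$ of them, we get a family of $\Q$-factorial quartic double solids with $n$ nodes
and with $34-n-15=19-n$ moduli.

The intermediate Jacobians of their resolutions have dimension $10-n$.
For $n=7,8,9,10$ they depend on at most $6$, $3$, $1$ and $0$ parameters, respectively.
Hence the period map has a connected fiber component of dimension at least $6$.
By Theorem~\ref{theorem:countable}, this component meets uncountably many birational classes.
\end{proof}

\end{document}
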